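\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\pE}{\widetilde{\mathbb{E}}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\SOS}{\mathrm{SoS}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Subexponential LPs Cannot Simulate SDPs for Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
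We show that linear programs need size $2^{n^{1-o(1)}}$ to match a polynomial-size semidefinite program for Max-Cut, even up to a fixed additive error. For every $\delta>0$ and all large $n$, every linear programming relaxation with at most $2^{n^{1-\delta}}$ inequalities gives value above $0.8578$ to some $n$-vertex graph whose degree-$4$ Sum-of-Squares value is at most $0.8577$. The gap does not depend on $\delta$, and size $2^n$ suffices to solve Max-Cut exactly.

Hopkins, Schramm and Trevisan \cite{HST} showed that subexponential linear programs qualitatively match semidefinite programs for Max-Cut and Unique Games, and asked how universal this phenomenon is. Our result shows that, instance by instance, it fails already for Max-Cut. It fails even for $n^{1-\delta}$ rounds of Sherali-Adams with a semidefinite constraint imposed after every conditioning. For constraint satisfaction problems of larger constant arity, and Sum-of-Squares of larger constant degree, the gap can be made $1-\eps$ versus $\eps$.

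The main ingredient is a Sherali-Adams lower bound of nearly linear degree that does not come from pairwise independence.
\end{abstract}

\section{Introduction}

A convex relaxation of Max-Cut takes a weighted graph and returns an upper bound on the fraction of the edge weight that a bipartition can cut. Linear programs (LPs) and semidefinite programs (SDPs) are the two standard sources of such bounds. This paper is about the cost of replacing the second by the first. If an SDP of polynomial size proves that the maximum cut is at most $s$, how large must an LP be to prove that it is at most $s+\eps$? Size $2^n$ is always enough.

The classical hard examples are sparse random graphs. The Goemans-Williamson SDP \cite{GW} certifies that their maximum cut is at most $\frac12+\eps$. Charikar, Makarychev and Makarychev \cite{CMM09} showed that the Sherali-Adams hierarchy needs degree $n^{c(\eps)}$ to certify even $1-\eps$, and Kothari, Meka and Raghavendra \cite{KMR} deduced a lower bound of the form $2^{n^{c'(\eps)}}$ for all LPs. One might have expected the true answer to be exponential.

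The results that followed pointed the other way. O'Donnell and Schramm \cite{OS19} showed that Sherali-Adams of degree $n^\alpha$ certifies a bound of $0.51$ for these graphs, where $\alpha\to0$ as their average degree grows. Hopkins, Schramm and Trevisan \cite{HST} treated arbitrary graphs. For every $\alpha>0$, they showed that degree $n^\alpha$ beats the ratio $\frac12$ for Max-Cut, and that it gives guarantees for Unique Games of the kind previously obtained by spectral and semidefinite methods. Kothari and Lin \cite{KL26a} recently showed that Sherali-Adams nearly matches the known Sum-of-Squares refutations of random and semirandom constraint satisfaction problems (CSPs) of every arity.

The authors of \cite{HST} ask how far this phenomenon extends. Their example of its failure, Max-QP, lies outside the CSP setting: there the difference between the two relaxations is a vanishing fraction of the total weight. The lower bounds for approximating spectrahedra by polytopes \cite{BFPS,Faw21} also measure error on a finer scale. For CSPs with a constant gap, the linear-degree Sherali-Adams lower bounds that we know of all come from pairwise independence \cite{Gri01,Sch08,BGMT12}, and such instances are hard for Sum-of-Squares as well \cite{BCK15}. It therefore remained possible that, for every $\eps>0$, each constant level of Sum-of-Squares can be matched on every CSP instance, up to additive error $\eps$, by an LP of size $2^{n^{1-\delta}}$ for some $\delta>0$.

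We show that this is false for Max-Cut and Sum-of-Squares of degree $4$.

\subsection{Our Results}

We write $\SOS_d(G)$ for the value of the degree-$d$ Sum-of-Squares relaxation, an SDP of size $n^{O(d)}$. LP relaxations are taken in the general sense of \cite{CLRS,KMR}: the feasible region is any polyhedron that depends only on $n$.

\begin{theorem}[Main Result for Max-Cut]\label{th:main}
For every $\delta>0$ and all sufficiently large $n$, every LP relaxation of $n$-vertex Max-Cut of size at most $2^{n^{1-\delta}}$ has value greater than $0.8578$ on some weighted graph $G$ with $\SOS_4(G)\le0.8577$.
\end{theorem}

The two constants are not optimized. What matters is that they are independent of $\delta$. For a fixed gap, the separation obtained from \cite{CMM09,KMR} is $2^{n^c}$ for a fixed $c<1$, and Theorem~\ref{th:main} raises the exponent to $1-o(1)$.

There is also a geometric formulation. Let $\mathcal S_n$ be the set of second moment matrices of degree-$4$ pseudoexpectations. Suppose that a polytope contains $xx^\top$ for every $x\in\{\pm1\}^n$, and that each of its points agrees with some point of $\mathcal S_n$ up to $10^{-4}$ \emph{in every entry}. Its Max-Cut value then exceeds $\SOS_4$ by at most $\frac12\cdot10^{-4}$, so its extension complexity is at least $2^{n^{1-o(1)}}$.

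Theorem~\ref{th:main} follows from a lower bound for the Sherali-Adams hierarchy. This lower bound holds for a stronger hierarchy $\SA^+$, in which the second moment matrix must remain positive semidefinite after every conditioning. That is the constraint on which global correlation rounding relies \cite{BRS11}.

\begin{theorem}[Main Result for Hierarchies]\label{th:sa}
For every $\delta>0$ and all sufficiently large $n$, there is an $n$-vertex weighted graph $G$ with
\[
\SOS_4(G)\le0.8577\qquad\text{and}\qquad \SA^+_r(G)\ge0.85788\quad\text{for }r=\lfloor n^{1-\delta}\rfloor .
\]
\end{theorem}

The best-known instances that fool Sherali-Adams together with a semidefinite constraint, and yet are easy for Sum-of-Squares, are those of \cite{KS09,RS09} (see \cite{BBH12,OZ13}). They withstand $(\log\log n)^{\Omega(1)}$ rounds.

For Max-Cut the gap in Theorem~\ref{th:main} cannot be replaced by $1-\eps$ versus $\frac12+\eps$ with $\eps$ arbitrarily small, by the main theorem of \cite{HST}. For other CSPs there is no such limit.

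\begin{theorem}[Main Result for General CSPs]\label{th:csp}
For every $\eps>0$ there are a Boolean predicate $P$ and an integer $d$ with the following property. For every $\delta>0$ and all sufficiently large $n$, every LP relaxation of $n$-variable Max-$P$ of size at most $2^{n^{1-\delta}}$ has value greater than $1-\eps$ on some instance whose degree-$d$ Sum-of-Squares value is at most $\eps$.
\end{theorem}

\subsection{Overview of the proof of our results}

\paragraph{Many weak correlations.}
Let $H$ be a $k\times k$ orthogonal matrix with entries $\pm k^{-1/2}$, and consider the payoff $\frac1kx^\top Hy$ on $2k$ bits. A distribution with $\E x_ay_b\approx\frac12H(a,b)$ earns a constant payoff, although every pair of its bits is nearly independent. We place many such \emph{blocks} at random, so that each variable lies in $D$ of them, where $D$ is a large absolute constant. An SDP certifies that the average payoff is $O(1/\sqrt D)$.

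We want Sherali-Adams to believe that the payoff is at least $\frac12$. As in \cite{CMM09}, it is enough to find a matrix $M$, with the right entries on each block, whose small principal submatrices are all positive semidefinite. The signs of Gaussians with these covariances then form consistent local distributions.

\paragraph{Why the degree is nearly linear.}
We let $M$ propagate correlations along chains of up to $t$ blocks. After $t$ steps the correlations of one variable have spread over up to $k^t$ variables, but their total squared size has grown only by $D^t$. We take $t$ proportional to $\log n/\log k$, so that $D^t$ is an arbitrarily small power of $n$ when $k$ is large. This small power is all that we lose in the degree.

The difficulty is that $t$ must far exceed the girth of the instance. A typical pair of variables correlated by $M$ is joined by very many chains, and $M$ is a signed sum over all of them. It cannot be compared entry by entry with a covariance matrix on a tree.

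\paragraph{Localizing a test vector.}
We instead treat one sparse test vector $v$ at a time. As $v$ propagates its norm is preserved, so it has few large coordinates. Large coordinates that arrive from different directions rarely meet, and the failure probability is small enough for a union bound over $v$. From this we construct a small set $Z$ such that only chains inside $Z$ contribute noticeably to $v^\top Mv$.

Inside any small set, long chains have negligible total weight. The sum over chains in $Z$ can therefore be extended to infinite length. A short argument in the style of the Ihara-Bass formula shows that the infinite sum is positive definite.

\paragraph{From blocks to Max-Cut.}
The payoff of a block has coefficients of total size $\sqrt k$. Read directly as a CSP, it gives a gap of only $O(1/\sqrt k)$, which vanishes with $\delta$. However, the payoff is \emph{robust}: changing an $\eta$ fraction of the bits changes it by $O(\sqrt\eta)$, whatever the value of $k$.

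This is the situation for which PCPs of proximity were designed \cite{BGH06,DR06}. We encode each block by its long code \cite{BGS98,Has01}, read the payoff off the code with two queries, and test that the encoded string is close to the actual variables. The resulting gap is independent of $k$, and the soundness proof can be carried out in degree $4$. Masking the variables with random signs makes the Sherali-Adams solution satisfy the constraints of $\SA^+$.

\paragraph{From Sherali-Adams to all LPs.}
We use the framework of \cite{CLRS,LRS15}, in which the hard instance is placed on a random subset of a larger vertex set. The theorem of \cite{KMR} increases the number of vertices polynomially, which would ruin our exponent. Kothari and Lin \cite{KL26b} have a nearly lossless transfer theorem, but it starts from a Sum-of-Squares lower bound. We give a short direct argument that is sufficient when the degree is nearly linear. It is a tool here; our contribution is the family of instances.

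\subsection{Discussion}

Our theorems compare relaxations instance by instance. They do not separate the \emph{worst-case} approximation ratios of LPs and SDPs for Max-Cut, and they are consistent with the algorithms of \cite{OS19,HST}. The solutions in Theorem~\ref{th:sa} satisfy the Goemans-Williamson constraints, so the use of degree $4$ is essential for our graphs.

The construction suggests where the extra power of Sum-of-Squares lies. The certificate for our graphs is an eigenvalue-type bound for a matrix whose entries are individually tiny. That matrix does not appear in the objective function, and the certificate reaches it by decoding. The approximate Cauchy-Schwarz inequality for Sherali-Adams \cite{KL26a} has an error that grows with the $\ell_1$ norm of the coefficients. Our results show that, in general, a large $\ell_1$ norm cannot be avoided by choosing a different certificate, even when the objective has bounded norm and constant slack is allowed.

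\paragraph{Open Problems}
\begin{enumerate}
\item \emph{A truly exponential separation?} We take $k=2^{\Theta(1/\delta^2)}$, and the long code has size doubly exponential in $k$, so our $o(1)$ tends to zero very slowly. Is the right bound in Theorem~\ref{th:main} $2^{\Omega(n)}$?
\item \emph{Larger gaps for Max-Cut?} For which pairs of constants does Theorem~\ref{th:main} hold?
\item \emph{Worst-case ratios?} Can any relaxation of size $2^{n^{1-\delta}}$ approximate Max-Cut within a constant factor strictly better than that of \cite{GW}?
\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:prelim} contains definitions and standard facts. Section~\ref{sec:maxcut} proves Theorems~\ref{th:main} and~\ref{th:sa}, and Section~\ref{sec:csp} proves Theorem~\ref{th:csp}. Appendix~\ref{app:transfer} proves the transfer lemma. Appendix~\ref{app:sparse} contains a routine first moment calculation.

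\section{Preliminaries}\label{sec:prelim}

Section~\ref{sec:graphs} fixes conventions for graphs and CSPs. Sections~\ref{sec:pe} and~\ref{sec:lp} define the relaxations that we compare, and Section~\ref{sec:facts} lists the facts that we quote. Logarithms are to base $2$. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices.

\subsection{Graphs and CSPs}\label{sec:graphs}

A Max-Cut instance is a graph $G$ with nonnegative edge weights $w_{ij}$ summing to $1$. Isolated vertices are allowed. For $x\in\{\pm1\}^n$ we write $\cut_G(x)=\sum_{ij}w_{ij}(1-x_ix_j)/2$.

For a Boolean predicate $P$, an instance $I$ of Max-$P$ is a distribution over tuples of variables, with repetitions allowed. Its objective $\val_I(x)$ is the probability that $x$ satisfies $P$ on a random tuple.

Polynomials are always regarded as functions on the cube, and degree means the degree of the multilinear expansion. An \emph{$r$-junta} is a function of at most $r$ variables.

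\subsection{Pseudoexpectations}\label{sec:pe}

\begin{definition}[Sherali-Adams]
A degree-$r$ \emph{Sherali-Adams pseudoexpectation} is a linear functional $\pE$ on polynomials of degree at most $r$, with $\pE1=1$ and $\pE J\ge0$ for every nonnegative $r$-junta $J$. Equivalently, it is a family of distributions on the sets of at most $r$ variables that agree on intersections.

It is an \emph{$\SA^+$ pseudoexpectation} if, in addition, $\pE[Jp^2]\ge0$ for every nonnegative $(r-2)$-junta $J$ and every $p$ of degree at most $1$.
\end{definition}

\begin{definition}[Sum-of-Squares]
For even $d$, a degree-$d$ \emph{Sum-of-Squares pseudoexpectation} is a linear functional $\pE$ on polynomials of degree at most $d$, with $\pE1=1$ and $\pE p^2\ge0$ for every $p$ of degree at most $d/2$.
\end{definition}

We write $\SA_r(I)$, $\SA_r^+(I)$ and $\SOS_d(I)$ for the maximum of $\pE\val_I$ over the corresponding functionals. By duality, $\SOS_d(I)\le s$ if and only if $s-\val_I$ is a sum of squares of polynomials of degree at most $d/2$. See \cite{FKP19} for background.

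\subsection{Linear Programming Relaxations}\label{sec:lp}

\begin{definition}[LP Relaxation \cite{CLRS,KMR}]
An \emph{LP relaxation} of a CSP on $n$ variables consists of a vector $v_x$ for each assignment $x$, a vector $w_I$ for each instance $I$, and a polyhedron $\mathcal P$ containing every $v_x$, such that $\ip{w_I,v_x}=\val_I(x)$. Its \emph{value} on $I$ is $\sup_{y\in\mathcal P}\ip{w_I,y}$. Its \emph{size} is the number of inequalities defining $\mathcal P$.
\end{definition}

Suppose that the size is $R$. Let $B_i(x)\ge0$ be the slack of $v_x$ in the $i$th inequality, and let $B_0=1$. If the value on $I$ is at most $c$, then Farkas' lemma gives numbers $\kappa_i(I)\ge0$ with
\begin{equation}\label{eq:farkas}
c-\val_I(x)=\sum_{i=0}^R\kappa_i(I)\,B_i(x)\qquad\text{for all }x.
\end{equation}

\subsection{Standard Facts}\label{sec:facts}

\begin{fact}[Grothendieck's inequality \cite{Kri79}]\label{fact:gro}
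For every real matrix $A$ and all unit vectors $\mathbf u_a$,
\[
\sum_{a,b}A(a,b)\ip{\mathbf u_a,\mathbf u_b}\le2\max_{x,x'\in\{\pm1\}^n}x^\top Ax' .
\]
\end{fact}

\begin{fact}[\cite{ES63}]\label{fact:girth}
For all $D\ge4$ and $g\ge3$ there is a $D$-regular graph of girth at least $g$ with at most $D^g$ vertices.
\end{fact}

We also use two elementary facts. Standard Gaussians with correlation $\rho$ have signs with correlation $\frac2\pi\arcsin\rho$. A binomial variable with mean at most $\ee^{-2}\lambda$ is at least $\lambda$ with probability at most $\ee^{-\lambda}$.

\section{A Nearly Exponential Separation for Max-Cut}\label{sec:maxcut}

The proof has three ingredients, which we state first.

\paragraph{A block instance that fools Sherali-Adams}

\begin{definition}[Block Instance]
A \emph{$k$-block instance} is a set $V$ of $\pm1$ variables together with a list of blocks. A \emph{block} $\sigma$ is a set of $2k$ variables, split into halves $\sigma^L,\sigma^R$ of size $k$, with an orthogonal matrix $H_\sigma$ indexed by $\sigma^L\times\sigma^R$. Its \emph{payoff} is
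\[
h_\sigma(z)=\frac1k\sum_{a\in\sigma^L,\,b\in\sigma^R}H_\sigma(a,b)\,z_az_b ,
\]
which lies in $[-1,1]$ for $z\in\{\pm1\}^\sigma$. The \emph{vector value} of the instance is the maximum, over unit vectors $(\mathbf u_a)_{a\in V}$, of $\E_\sigma\frac1k\sum_{a,b}H_\sigma(a,b)\ip{\mathbf u_a,\mathbf u_b}$, where $\sigma$ is a uniformly random block.
\end{definition}

\begin{theorem}\label{th:block}
For every $\delta\in(0,1)$ there is a $k$ such that, for all sufficiently large multiples $N$ of $k$, some $k$-block instance with at most $N^{1+\delta}$ variables and at most $N^{1+\delta}$ blocks has the following properties.
\begin{enumerate}
\item[(a)] Its vector value is at most $1/20$.
\item[(b)] Some Sherali-Adams pseudoexpectation of degree $\lfloor N^{1-\delta}\rfloor$ has $\pE h_\sigma\ge1/2$ for every block $\sigma$.
\end{enumerate}
\end{theorem}

We prove this in Sections~\ref{sec:instance} to~\ref{sec:decay}.

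\paragraph{A reduction whose gap is independent of the block size}

\begin{lemma}\label{lem:gadget}
For every $k$ there is a $C_k$ such that every $k$-block instance with at most $m$ variables and at most $m$ blocks gives a weighted graph $G$, on at most $C_km$ vertices, with the following properties.
\begin{enumerate}
\item[(a)] If the vector value is at most $1/20$, then $\SOS_4(G)\le0.8577$.
\item[(b)] If $r\ge2$ and some Sherali-Adams pseudoexpectation of degree $4kr$ has $\pE h_\sigma\ge1/2$ for all $\sigma$, then $\SA_r^+(G)\ge0.85788$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:gadget}.

\paragraph{Transfer to all LPs}
A \emph{copy} of an instance is obtained by renaming its variables injectively into a larger set.

\begin{lemma}\label{lem:transfer}
Let $I$ be an $n$-variable instance of a Boolean CSP of arity at most $r$, where $r\le n$. Suppose that $\SA_r(I)\ge c+\gamma$ with $\gamma>0$. Then every LP relaxation on at least $n\lceil100n/r\rceil$ variables, of size less than $\gamma2^r-1$, has value greater than $c$ on some copy of $I$.
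\end{lemma}

The proof is in Appendix~\ref{app:transfer}.

\paragraph{Putting things together}
The first two ingredients give Theorem~\ref{th:sa}, because $k$ affects the size of the graph only by a constant factor. The third then gives Theorem~\ref{th:main}, because $n/r$ is a small power of $n$. The parameters are checked in Section~\ref{sec:together}.

\subsection{A random block instance}\label{sec:instance}

Fix $\delta\in(0,1)$ and let $D=2^{14}$. Let $k$ be a power of two with $\log k\ge10^6\delta^{-2}\log D$. Let $N$ be a large multiple of $k$, and set
\[
\ell=\frac{\log N}{\log k},\qquad t=\Big\lceil\frac{2400\,\ell}{\delta}\Big\rceil,\qquad\Lambda=N^{\delta/100}.
\]
All asymptotics are for $N\to\infty$ with $\delta$ and $k$ fixed. By the choice of $k$ we have $D^{3t}\le\Lambda$ for large $N$. Any fixed polynomial in $k$, $D$ and $\log N$ is also at most $\Lambda$ for large $N$.

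Let $\cB$ be a $D$-regular \emph{base graph} of girth at least $t+2$ with at most $D^{t+2}$ vertices (Fact~\ref{fact:girth}). By a \emph{walk} in $\cB$ we always mean a non-backtracking walk. There is one walk of length $0$ at each vertex. The total number of walks of length at most $t$ is at most $2D^{2t+2}\le\Lambda$.

Give each base vertex $u$ a set $V_u$ of $N$ variables, and let $V$ be their disjoint union. For each base edge $e$ and each endpoint $u$ of $e$, choose a uniformly random bijection $\phi_{e,u}:V_u\to[N/k]\times[k]$ and uniformly random signs $(\xi_{e,a})_{a\in V_u}$. All these choices are independent.

Call one endpoint of each base edge left and the other right. The edge $e=\{u,w\}$ has $N/k$ blocks. The $j$th block $\sigma$ consists of the variables of $V_u$ and $V_w$ that are mapped to $\{j\}\times[k]$. Fix an orthogonal matrix $H$ with entries $\pm k^{-1/2}$. If $a\in\sigma^L$ is mapped to $(j,i)$ and $b\in\sigma^R$ is mapped to $(j,i')$, we set
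\[
H_\sigma(a,b)=\xi_{e,a}\,\xi_{e,b}\,H(i,i').
\]
There are $|V|\le\Lambda N$ variables and $|V|D/(2k)\le\Lambda N$ blocks.

\begin{lemma}\label{lem:vector}
With probability $1-o(1)$ the vector value is at most $1/20$.
\end{lemma}
\begin{proof}
Let $m=|V|D/(2k)$ be the number of blocks. Fix $x,x'\in\{\pm1\}^V$, and condition on everything except the signs at left endpoints. Then $\sum_\sigma x_{\sigma^L}^\top H_\sigma x'_{\sigma^R}$ is a sum of independent random signs. By orthogonality, the squares of its coefficients sum to $mk$. By Hoeffding's inequality it exceeds $mk/40$ with probability at most
\[
\exp(-mk/3200)=\exp(-|V|D/6400)\le\ee^{-2|V|}.
\]
Take a union bound over the $4^{|V|}$ pairs $x,x'$, and apply Fact~\ref{fact:gro}.
\end{proof}

\subsection{A locally positive semidefinite matrix}\label{sec:psd}

From now on base edges are directed, and $\bar e$ is the reverse of $e$. The edges $e$ and $\bar e$ have the same blocks and the same bijections.

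For $e=(u,w)$, let $U_e$ be the $V\times V$ matrix whose $(b,a)$ entry, for $a\in V_u$ and $b\in V_w$ in a common block $\sigma$, is the entry of $H_\sigma$ belonging to this pair. Its other entries are zero. Thus $U_e$ maps $\R^{V_u}$ isometrically onto $\R^{V_w}$, and $U_{\bar e}=U_e^\top$.

For a walk $\omega=(e_1,\dots,e_j)$ let $U_\omega=U_{e_j}\cdots U_{e_1}$. For the walk of length $0$ at $u$, let $U_\omega$ be the projection onto $\R^{V_u}$. With $\rho=9/10$, define
\[
M=\sum_{|\omega|\le t}\rho^{|\omega|}\,U_\omega .
\]
This matrix is symmetric and $\|M\|\le\Lambda$. By the girth condition its diagonal entries are $1$, and
\begin{equation}\label{eq:Mblock}
M(a,b)=\rho H_\sigma(a,b)\qquad\text{for }a\in\sigma^L,\ b\in\sigma^R .
\end{equation}

\begin{theorem}\label{th:psd}
With probability $1-o(1)$, every vector $v$ with at most $N^{1-\delta}$ nonzero entries satisfies $v^\top Mv\ge-\frac1{10}\|v\|^2$.
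\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:block}, assuming Theorem~\ref{th:psd}]
Fix an instance satisfying Lemma~\ref{lem:vector} and Theorem~\ref{th:psd}. The matrix $(10M+\mathrm{Id})/11$ has unit diagonal, and its principal submatrices of order at most $N^{1-\delta}$ are positive semidefinite. On each set of at most $N^{1-\delta}$ variables, take the signs of a centered Gaussian vector with this covariance. These distributions agree on intersections. By \eqref{eq:Mblock} and the inequality $y\arcsin y\ge y^2$,
\[
\pE h_\sigma=\frac1k\sum_{a,b}H_\sigma(a,b)\cdot\frac2\pi\arcsin\Big(\frac9{11}H_\sigma(a,b)\Big)\ge\frac2\pi\cdot\frac9{11}>\frac12 .\qedhere
\]
\end{proof}

To prove Theorem~\ref{th:psd} we restrict the propagation to a set $Z\subseteq V$. Let $P_Z$ be the projection onto $\R^Z$. Put $T_e=P_ZU_eP_Z$ and $T_\omega=T_{e_j}\cdots T_{e_1}$, with $T_\omega=P_ZU_\omega$ for walks of length $0$. Let
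\[
M_Z=\sum_{|\omega|\le t}\rho^{|\omega|}\,T_\omega .
\]
The next two lemmas are proved in Sections~\ref{sec:local} and~\ref{sec:decay}.

\begin{lemma}[Localization]\label{lem:local}
Fix $v$ with $\|v\|\le1$ and $|\supp v|\le N^{1-\delta}$. With probability at least $1-\Lambda\exp(-\Lambda^3N^{1-\delta})$, there is a set $Z$ with $|Z|\le N^{1-\delta/2}$ and $|v^\top(M-M_Z)v|\le N^{-\delta/5}$.
\end{lemma}

\begin{lemma}[Decay]\label{lem:decay}
With probability $1-o(1)$, we have $\|T_\omega\|\le N^{-1/2}$ for every set $Z$ with $|Z|\le N^{1-\delta/2}$ and every walk $\omega$ of length $t$.
\end{lemma}

Decay implies positivity. The argument uses the message recursion behind the Ihara-Bass formula \cite{Bas92}; compare \cite{FM17}.

\begin{lemma}\label{lem:positive}
If $\|T_\omega\|\le N^{-1/2}$ for all walks of length $t$, then $M_Z\succeq-o(1)\cdot\mathrm{Id}$, uniformly in $Z$.
\end{lemma}
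\begin{proof}
Each $T_e$ has norm at most $1$. For $i\ge1$, a walk with $it\le|\omega|<(i+1)t$ therefore has $\|T_\omega\|\le N^{-i/2}$, and there are at most $\Lambda^{i+1}$ such walks. Hence the series
\[
\Gamma(\lambda)=\sum_\omega\lambda^{|\omega|}T_\omega ,
\]
taken over walks of all lengths, converges uniformly for $\lambda\in[0,\rho]$, and
\[
\|\Gamma(\rho)-M_Z\|\le\sum_{i\ge1}\Lambda^{i+1}N^{-i/2}=o(1).
\]
We view $\Gamma(\lambda)$ as a symmetric operator on $\R^Z$. It is continuous in $\lambda$, and $\Gamma(0)$ is the identity. To see that $\Gamma(\rho)$ is positive definite, it is enough to show that no $\Gamma(\lambda)$ is singular.

Suppose that $\Gamma(\lambda)x=0$. Let $y_e$ be the sum of $\lambda^{|\omega|}T_\omega x$ over all walks whose last edge is $e$, and let $x_u$ be the part of $x$ in $V_u$. The hypothesis says that
\[
x_u+\sum_{e'\text{ into }u}y_{e'}=0\qquad\text{for every }u.
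\]
Since walks do not backtrack, for $e=(u,w)$ we get
\[
y_e=\lambda T_e\Big(x_u+\sum_{e'\text{ into }u,\ e'\ne\bar e}y_{e'}\Big)=-\lambda T_e\,y_{\bar e}.
\]
Thus $\|y_e\|\le\lambda\|y_{\bar e}\|\le\lambda^2\|y_e\|$. Every $y_e$ is therefore zero, and so $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:psd}]
Let $\mathcal N$ be the set of vectors of norm at most $1$ that have at most $N^{1-\delta}$ nonzero entries, all of them multiples of $1/N$. Then
\[
|\mathcal N|\le\big(|V|(2N+1)\big)^{N^{1-\delta}}\le\exp(\Lambda N^{1-\delta}).
\]
So with probability $1-o(1)$, Lemma~\ref{lem:local} holds for every $v\in\mathcal N$ and Lemma~\ref{lem:decay} holds too. By Lemma~\ref{lem:positive}, we then have $v^\top Mv\ge-o(1)$ on $\mathcal N$.

Now let $v$ be any unit vector with at most $N^{1-\delta}$ nonzero entries. Rounding its entries toward zero gives a point of $\mathcal N$ within distance $N^{-1/2}$. This changes $v^\top Mv$ by at most $2\Lambda N^{-1/2}=o(1)$.
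\end{proof}

\subsection{Localizing a sparse vector}\label{sec:local}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\tau=N^{-1/2+\delta/4}$. For $e=(u,w)$ and $b\in V_u$, define
\[
\mu_e(b)=\max_\omega|(U_\omega v)(b)| ,
\]
where $\omega$ ranges over the walks of length less than $t$ that end at $u$ and can be continued by $e$. Let
\[
A_e=\{b\in V_u:\mu_e(b)\ge\tau\},
\]
and let $Y_e\subseteq V_w$ be the set of variables whose block of $e$ meets $A_e$. Each $U_\omega v$ has norm at most $1$, so $|A_e|\le\Lambda\tau^{-2}$. With $\nu=k\Lambda N^{1-\delta/2}$ we have
\[
|Y_e|\le k|A_e|\le\nu\le N/2 .
\]

\emph{Step 1: there are few collisions.} Call a block \emph{crowded} for $e$ if it is a block of $e$ that contains two or more points of $A_e$. By the girth condition, the walks defining $A_e$ use neither $e$ nor $\bar e$. So $A_e$ is independent of $\phi_{e,u}$. Expose $\phi_{e,u}$ on $A_e$ one point at a time. Each point lands in the block of an earlier point with probability at most $2\nu/N$.

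Next let $e\ne e'$ be two edges into $w$. Neither $Y_{e'}$ nor the set of indices of blocks meeting $A_e$ depends on $\phi_{e,w}$, again by the girth condition. Given all other choices, $Y_e$ is thus a uniformly random subset of $V_w$ of a fixed size. If we expose it one point at a time, each point lands in $Y_{e'}$ with probability at most $2\nu/N$.

It follows that both the number of blocks crowded for $e$ and $|Y_e\cap Y_{e'}|$ are dominated by $\Bin(\lfloor\nu\rfloor,2\nu/N)$. This has mean at most $2k^2\Lambda^2N^{1-\delta}$. There are at most $\Lambda$ such counts in total. So, with the probability stated in the lemma, all of them are at most $\Lambda^3N^{1-\delta}$. Assume this from now on.

Let $Z_0$ consist of $\supp v$, all variables in crowded blocks, and all variables in the intersections $Y_e\cap Y_{e'}$. Then $|Z_0|\le\Lambda^5N^{1-\delta}$.

\emph{Step 2: the closure of $Z_0$ is small.} For $e=(u,w)$, and for $a\in V_w$ and $b\in V_u$ in a common block, draw an arc $a\to b$ with label $\mu_e(b)$ whenever $\mu_e(b)\ge2\sqrt k\,\tau$. The arcs point back toward the sources of large coordinates. Let $Z$ be the set of variables reachable from $Z_0$, including $Z_0$ itself.

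Every variable has at most $kD$ outgoing arcs. A variable $a\notin Z_0$ has at most one: it lies in at most one set $Y_e$, and the corresponding block contains only one point of $A_e$.

We claim that labels at least double at each variable outside $Z_0$. Let $a\to b\to c$ with $b\notin Z_0$, and let the first arc have label $\mu_e(b)=|(U_\omega v)(b)|$. As $v(b)=0$, the walk $\omega$ has a last edge $e'$. Therefore
\[
\mu_e(b)\le k^{-1/2}\sum_{c'}\mu_{e'}(c'),
\]
where $c'$ ranges over the $k$ variables opposite $b$ in its block of $e'$. The terms with $c'\notin A_{e'}$ contribute at most $\sqrt k\,\tau\le\mu_e(b)/2$ to the right side. So some $c'$ lies in $A_{e'}$, and $b\in Y_{e'}$. Since $b\notin Z_0$, this $c'$ is unique and is equal to $c$. We conclude that
\[
\mu_{e'}(c)\ge\tfrac12\sqrt k\,\mu_e(b)\ge2\mu_e(b).
\]

Labels lie in $[\tau,1]$. So a directed path whose interior avoids $Z_0$ has at most $\log N$ arcs, and it is determined by its first arc and its length. Hence
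\[
|Z|\le|Z_0|(1+kD\log N)\le\Lambda^6N^{1-\delta}\le N^{1-\delta/2}.
\]

\emph{Step 3: leaving $Z$ costs little.} Let $\omega=(e_1,\dots,e_j)$ with $1\le j\le t$, and put $y_i=U_{e_i}\cdots U_{e_1}v$. Since $P_Zv=v$, telescoping gives
\[
P_ZU_\omega v-T_\omega v=\sum_{i=1}^{j-1}T_{e_j}\cdots T_{e_{i+2}}\;P_ZU_{e_{i+1}}(\mathrm{Id}-P_Z)\,y_i .
\]
The entry of $U_{e_{i+1}}(\mathrm{Id}-P_Z)y_i$ at a variable $a\in Z$ is a sum of at most $k$ terms $\pm k^{-1/2}y_i(b)$ with $b\notin Z$. There is no arc $a\to b$, so $|y_i(b)|\le\mu_{e_{i+1}}(b)<2\sqrt k\,\tau$. The entry is therefore at most $2k\tau$ in absolute value, and each summand above has norm at most $2k\tau\sqrt{|Z|}$. Summing over $i$ and $\omega$,
\[
|v^\top(M-M_Z)v|\le\Lambda\cdot t\cdot2k\tau\cdot\Lambda^3N^{(1-\delta)/2}\le\Lambda^5N^{-\delta/4}=N^{-\delta/5}.\qedhere
\]
\end{proof}

\subsection{Decay of walks in a small set}\label{sec:decay}

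Let $\omega=(e_1,\dots,e_t)$ be a walk, with vertices $u_0,\dots,u_t$. These are distinct. Define a multigraph $\mathcal G_\omega$ whose nodes are the blocks of $e_1,\dots,e_t$. For $1\le j<t$, each variable $a\in V_{u_j}$ gives an edge, labeled $a$, between its block of $e_j$ and its block of $e_{j+1}$. The maximum degree is at most $2k$.

Let $L=\lfloor\delta\ell/60\rfloor$. For large $N$ we have $L-1\ge\delta\ell/100$. The following standard estimate is proved in Appendix~\ref{app:sparse}.

\begin{lemma}\label{lem:sparse}
With probability $1-o(1)$, for every walk $\omega$ of length $t$, every connected subgraph of $\mathcal G_\omega$ with $p\le N^{1-\delta/2}$ nodes has fewer than $p+p/(3L)$ edges.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Assume the conclusion of Lemma~\ref{lem:sparse}, and fix $Z$ and $\omega$. Let $\mathcal G$ be the subgraph of $\mathcal G_\omega$ formed by the edges with labels in $Z$ and their endpoints. It has at most $N^{1-\delta/2}$ edges and at most $N$ nodes.

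Expand the matrix product $T_\omega$. Every nonzero term is $\pm k^{-t/2}$, and is specified by a path in $\mathcal G$ with $t-1$ edges together with one of $k$ variables at each end. Let $W$ be the number of non-backtracking walks with $t-1$ edges in $\mathcal G$. Bounding the norm by the sum of the absolute values of the entries gives
\begin{equation}\label{eq:TW}
\|T_\omega\|\le k^{2-t/2}\,W .
\end{equation}

\emph{Peeling.} We use a path decomposition, as in \cite{ABLT06,CMM09}. Every nonempty subgraph of $\mathcal G$ contains one of the following:
\begin{enumerate}
\item[(i)] a node of degree at most $1$;
\item[(ii)] a component that is a cycle;
\item[(iii)] a path of $L$ nodes, each of degree exactly $2$.
\end{enumerate}
Suppose not, and take a component, with $p$ nodes and $q$ edges. Suppressing its nodes of degree $2$ leaves a multigraph of minimum degree at least $3$, with $q'\ge q/L$ edges and $p'\le2q'/3$ nodes. Then $q-p=q'-p'\ge q/(3L)\ge p/(3L)$, which contradicts Lemma~\ref{lem:sparse}.

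Delete the nodes of $\mathcal G$ in stages, each time removing a set of the first available type among (i), (ii) and (iii). Each node then has at most two edges to nodes removed at the same stage or later.

Call a step of a walk \emph{up}, \emph{flat} or \emph{down} according to whether it goes to a node removed later, at the same stage, or earlier. An up or flat step has at most two choices given its start. A down or flat step has at most two choices given its end.

A \emph{valley} is a maximal run of consecutive nodes from one stage that is entered by a down step and left by an up step. The entering and leaving edges were both present at that stage, and the walk does not backtrack. So the stage was of type (iii), and the run traverses the whole path. In particular each valley contains $L-1$ flat steps.

\emph{Counting.} Fix one of the at most $3^t$ sequences of step types, and let $m$ be its number of valleys. We bound the number of walks with this sequence in two ways.

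First, cut the walk at the first node of each valley. Each piece consists of up or flat steps followed by down or flat steps. Given the $m+2$ endpoints of the pieces, we can reconstruct each piece from its two ends with at most two choices per step. This gives at most $N^{m+2}2^t$ walks. If $m\le t/(4\ell)$, this is at most $N^22^tk^{t/4}$.

Second, reading the walk forward gives at most $N2^tk^{\#\text{down}}$ walks, and reading it backward gives at most $N2^tk^{\#\text{up}}$. The geometric mean of these bounds is at most $N2^tk^{(t-m(L-1))/2}$. If $m>t/(4\ell)$, this is at most $N2^tk^{t/2-\delta t/800}$.

Altogether $W\le6^tN^2k^{t/2-\delta t/800}$. Our choice of $t$ gives $k^{\delta t/800}\ge N^3$. By \eqref{eq:TW},
\[
\|T_\omega\|\le k^26^t/N\le\Lambda^2/N\le N^{-1/2}.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{th:block}.

\subsection{From blocks to Max-Cut}\label{sec:gadget}

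We now prove Lemma~\ref{lem:gadget}. We first build a quadratic objective $Q$ in new $\pm1$ variables, and then turn it into a graph.

\paragraph{A gadget for parity.}
Let $K$ be the $4\times4$ orthogonal matrix with $-\frac12$ on the diagonal and $\frac12$ elsewhere. If $y\in\{\pm1\}^4$ has $y_1y_2y_3y_4=1$, then $Ky\in\{\pm1\}^4$. Otherwise $Ky$ has one entry $\pm2$ and three zeros. This is a form of the gadget used in \cite{TSSW00,Has01}. For $y,w\in\{\pm1\}^4$ let
\[
\Delta(y,w)=\|w-Ky\|^2=8-2w^\top Ky .
\]

\begin{lemma}\label{lem:parity}
Every degree-$4$ Sum-of-Squares pseudoexpectation has $\pE[1-y_1y_2y_3y_4]\le\frac32\pE\Delta(y,w)$.
\end{lemma}
\begin{proof}
The description of $Ky$ above, together with $w_j^2=1$, gives the identity
\[
6(1-y_1y_2y_3y_4)=\sum_j\big((Ky)_j^2-1\big)^2=\sum_j\big((Ky)_j-w_j\big)^2\big((Ky)_j+w_j\big)^2 .
\]
The form $(Ky)_j+w_j$ can be written as $\sum_ic_iv_i$, where the $v_i$ are signed variables, $c_i\ge0$ and $\sum_ic_i=3$. Hence
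\[
9-\big((Ky)_j+w_j\big)^2=\sum_{i<i'}c_ic_{i'}(v_i-v_{i'})^2 .
\]
Multiplying by $((Ky)_j-w_j)^2$ and summing over $j$ shows that $9\Delta-6(1-y_1y_2y_3y_4)$ is a sum of squares of quadratics.
\end{proof}

\paragraph{The objective.}
For each variable $a\in V$ introduce two variables $X'_a,X''_a$, and write $X_a=X'_aX''_a$.

For each block $\sigma$ let $\Omega=\{\pm1\}^\sigma$. Introduce a variable $F_\sigma(f)$ for every function $f:\Omega\to\{\pm1\}$. For $a\in\sigma$ let $\chi_a$ be the function $z\mapsto z_a$. For every $a\in\sigma$ and every $f$, introduce four variables $w_{\sigma,a,f}\in\{\pm1\}^4$, and put
\[
y_{\sigma,a,f}=\big(X'_a,\ X''_a,\ F_\sigma(f),\ F_\sigma(f\chi_a)\big).
\]

Let $\beta(z)=(2+h_\sigma(z))/6$, which lies in $[\frac16,\frac12]$. Below, $f$ and $a\in\sigma$ are uniformly random. The function $g:\Omega\to\{\pm1\}$ is independent of them and has independent values with $\E g(z)=\beta(z)$. Define
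\begin{align*}
\Phi_\sigma&=6\E_{f,g}F_\sigma(f)F_\sigma(fg)-2-\tfrac52\Big(1+\E_fF_\sigma(f)F_\sigma(-f)\Big),\\
\Delta_\sigma&=\E_{a,f}\Delta(y_{\sigma,a,f},w_{\sigma,a,f}),\\
Q&=\E_\sigma\big[\Phi_\sigma-15\Delta_\sigma\big].
\end{align*}

\begin{lemma}\label{lem:sound}
If the vector value is at most $1/20$, then every degree-$4$ Sum-of-Squares pseudoexpectation has $\pE Q\le3/10$.
\end{lemma}
\begin{proof}
Fix a block $\sigma$, and drop it from the notation for $F_\sigma$ and $h_\sigma$. For $\alpha\subseteq\Omega$ define
\[
\widehat F(\alpha)=\E_fF(f)\prod_{z\in\alpha}f(z),\qquad p_\alpha=\widehat F(\alpha)^2 .
\]
Each $\widehat F(\alpha)$ is a linear form in our variables. So $\pE p_\alpha\ge0$ and $\pE p_\alpha p_{\alpha'}\ge0$, and Parseval's identity gives $\sum_\alpha p_\alpha=1$.

Let $z^\alpha\in\Omega$ be the coordinatewise product of the elements of $\alpha$. Expanding in Fourier series,
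\[
\Phi_\sigma=\sum_\alpha p_\alpha\Big(6\prod_{z\in\alpha}\beta(z)-2-5\cdot\mathbf 1[\,|\alpha|\text{ even}\,]\Big).
\]
The bracket equals $h(z^\alpha)$ when $|\alpha|=1$. For all other $\alpha$ it is at most $-1\le h(z^\alpha)$. Hence
\begin{equation}\label{eq:s1}
\pE\Phi_\sigma\le\pE\sum_\alpha p_\alpha h(z^\alpha).
\end{equation}

Give $\R^\sigma$ the inner product $\ip{z,z'}=\E_{a\in\sigma}z_az'_a$. Then $h(z)=\ip{z,Sz}$, where
$S=\left(\begin{smallmatrix}0&H_\sigma\\H_\sigma^\top&0\end{smallmatrix}\right)$
is symmetric and orthogonal. For a vector $q$ of quadratic polynomials, put $|q|^2=\pE\ip{q,q}$. This defines a seminorm, and the form $\pE\ip{\cdot,\cdot}$ obeys the Cauchy-Schwarz inequality.

We apply this to two vectors of quadratic polynomials: $X=(X_a)_{a\in\sigma}$, for which $|X|=1$, and
\[
\bar z=\sum_\alpha p_\alpha z^\alpha ,\qquad\text{whose entries are}\qquad \bar z_a=\E_fF(f)F(f\chi_a).
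\]
Let $\eta=1-\pE\ip{X,\bar z}$. By Lemma~\ref{lem:parity},
\begin{equation}\label{eq:s2}
\eta\le\tfrac32\pE\Delta_\sigma .
\end{equation}

For every symmetric matrix $S'$ we have the identity
\[
\sum_\alpha p_\alpha\ip{z^\alpha,S'z^\alpha}-\ip{\bar z,S'\bar z}=\frac12\sum_{\alpha,\alpha'}p_\alpha p_{\alpha'}\ip{z^\alpha-z^{\alpha'},S'(z^\alpha-z^{\alpha'})}.
\]
Its pseudoexpectation is nonnegative when $S'\succeq0$. Taking $S'=\mathrm{Id}$ and $S'=\mathrm{Id}-S$ gives
\[
|\bar z|\le1\qquad\text{and}\qquad\pE\Big[\sum_\alpha p_\alpha h(z^\alpha)-h(\bar z)\Big]\le1-|\bar z|^2 .
\]
Also $|X-\bar z|^2+(1-|\bar z|^2)=2\eta$, so both terms on the left lie in $[0,2\eta]$. By Cauchy-Schwarz,
\[
\pE[h(\bar z)-h(X)]=\pE\ip{\bar z-X,\,S(\bar z+X)}\le2\sqrt{2\eta}\le\tfrac14+8\eta .
\]
Combining these bounds with \eqref{eq:s1} and \eqref{eq:s2},
\[
\pE\Phi_\sigma\le\pE h_\sigma(X)+\tfrac14+10\eta\le\pE h_\sigma(X)+\tfrac14+15\pE\Delta_\sigma .
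\]

Finally, each $X_a$ is quadratic and $X_a^2=1$. So $(\pE X_aX_b)_{a,b\in V}$ is a Gram matrix of unit vectors, and $\E_\sigma\pE h_\sigma(X)\le1/20$. Averaging over $\sigma$ gives $\pE Q\le\frac14+\frac1{20}$.
\end{proof}

\paragraph{The graph.}
Write $Q$ as the constant $-2-\frac52-120=-124.5$ plus a list of terms $\pm\lambda x_ix_j$ with $\lambda>0$, without combining terms. The matrix $K$ has twelve positive and four negative entries. So the positive terms have total weight $6+180=186$, and the negative terms have total weight $\frac52+60=62.5$. Every negative term has $i\ne j$.

For a negative term, add an edge $ij$ of weight $\lambda$. For a positive term, add a new vertex $x_*$ and join it to $i$ and to $j$ by edges of weight $\lambda$. Merge parallel edges. The two edges at $x_*$ contribute
\[
\lambda\cdot\frac{3+x_ix_j}2-\lambda\cdot\frac{(1+x_ix_*)(1+x_jx_*)}2
\]
to the cut. The product $(1+x_ix_*)(1+x_jx_*)$ is a quadratic polynomial with values in $\{0,4\}$. It is therefore a quarter of its own square, and it vanishes when $x_*=-x_i$.

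The total edge weight is $2\cdot186+62.5=434.5$. Normalize it to $1$, and call the resulting graph $G$. It has at most $C_km$ vertices, since each block creates a number of vertices that is bounded in terms of $k$. As $3\cdot186+62.5+124.5=745$, we obtain
\begin{equation}\label{eq:cut}
\cut_G=\frac{745+Q}{869}-\Sigma ,
\end{equation}
where $\Sigma$ is a sum of squares of quadratics that vanishes when every $x_*$ is set to $-x_i$.

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Part (a) follows from \eqref{eq:cut} and Lemma~\ref{lem:sound}, since $745.3/869<0.8577$.

For part (b), call each single variable $a\in V$ and each block $\sigma$ a \emph{group}. Give every group $\zeta$ an independent uniformly random sign $\theta_\zeta$. Given $z\in\{\pm1\}^V$, assign the vertices of $G$ by
\[
X'_a=\theta_a,\qquad X''_a=\theta_az_a,\qquad F_\sigma(f)=\theta_\sigma f(z_\sigma),\qquad w_{\sigma,a,f}=Ky_{\sigma,a,f},\qquad x_*=-x_i .
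\]
The entries of $y_{\sigma,a,f}$ have product $1$, so these are all $\pm1$ values. Under this assignment $\Delta_\sigma=0$, $\Phi_\sigma=6\beta(z_\sigma)-2=h_\sigma(z)$, and $\Sigma=0$.

Each vertex is assigned a sum of at most two terms $\theta_\zeta\psi(z)$, where $\psi$ depends only on the at most $2k$ variables of the group $\zeta$. Thus any $r$ vertices depend on at most $4kr$ coordinates of $z$. Define a functional on the vertices of $G$ by making this substitution, averaging over the signs $\theta$, and applying the given $\pE$. It is a degree-$r$ Sherali-Adams pseudoexpectation. By \eqref{eq:cut}, its value is at least $745.5/869>0.85788$.

It remains to check the constraints of $\SA^+$. Let $J$ be a nonnegative $(r-2)$-junta, and let $\mathcal A$ be the set of at most $2(r-2)$ groups used by its vertices. After substitution, a polynomial $p$ of degree at most $1$ has the form
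\[
p=p_{\mathcal A}+\sum_{\zeta\notin\mathcal A}\theta_\zeta\psi_\zeta(z),
\]
where $p_{\mathcal A}$ involves only the groups in $\mathcal A$, and $\psi_\zeta$ involves only the variables of $\zeta$. In the expansion of $Jp^2$, every cross term contains some $\theta_\zeta$ with $\zeta\notin\mathcal A$ to the first power. Hence
\[
\E_\theta[Jp^2]=\E_\theta[Jp_{\mathcal A}^2]+\sum_{\zeta\notin\mathcal A}\psi_\zeta^2\,\E_\theta[J].
\]
Each term on the right is a nonnegative $4kr$-junta in $z$, so its pseudoexpectation is nonnegative.
\end{proof}

\subsection{Proof of main theorem}\label{sec:together}

We may assume throughout that $\delta<1$.

\begin{proof}[Proof of Theorem~\ref{th:sa}]
Apply Theorem~\ref{th:block} with $\delta/4$ in place of $\delta$, and with $N=k\lfloor n^{1-\delta/3}\rfloor$. For large $n$ we have
\[
C_kN^{1+\delta/4}\le n\qquad\text{and}\qquad\lfloor N^{1-\delta/4}\rfloor\ge4kn^{1-\delta}.
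\]
Apply Lemma~\ref{lem:gadget}, and add isolated vertices to reach exactly $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $n_1=\lfloor n^{1-\delta/2}\rfloor$ and $r=\lfloor n_1^{1-\delta/4}\rfloor$. Theorem~\ref{th:sa} gives a graph $G$ on $n_1$ vertices with $\SOS_4(G)\le0.8577$ and $\SA_r(G)\ge0.85788$. Every copy of $G$ has the same bound on its Sum-of-Squares value.

Put $c=0.8578$ and $\gamma=8\cdot10^{-5}$. For large $n$ we have
\[
n_1\lceil100n_1/r\rceil\le n\qquad\text{and}\qquad\gamma2^r-1>2^{n^{1-\delta}}.
\]
Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\section{Larger Gaps for Other CSPs}\label{sec:csp}

We amplify the gap by checking many edges in one constraint. This adds no new variables, so it does not affect the exponent.

\begin{proof}[Proof of Theorem~\ref{th:csp}]
Let $s=0.8577$. For even $q$, let $P$ be the predicate on $2q$ bits that accepts when $x_{2i-1}\ne x_{2i}$ for at least $0.8578\,q$ indices $i$. The function
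\[
b(z)=\Pr[\Bin(q,z)\ge0.8578\,q]
\]
is a polynomial of degree $q$ that is increasing on $[0,1]$. Choose $q=q(\eps)$ so that $b(s)\le\eps$ and $b(0.85788)\ge1-\eps/4$. Let $d=2q+2$.

Let $G$ be a graph from Theorem~\ref{th:sa}, with $\SA_r(G)\ge0.85788$. Let $G'$ be the disjoint union of $\lceil4q^2/\eps\rceil$ equally weighted copies of $G$. A random constraint of the instance $I$ applies $P$ to $q$ independent random edges of $G'$. Thus $\val_I=b(\cut_{G'})$.

For Sherali-Adams, use the pseudoexpectation for $G$ independently on each copy. With probability at least $1-\eps/4$ the $q$ edges lie in distinct copies. In that case they are cut independently, each with probability at least $0.85788$. Hence $\SA_r(I)\ge1-\eps/2$.

For Sum-of-Squares, note that $\eps-b$ is nonnegative on $[0,s]$. By Luk\'acs' theorem \cite[Theorem~1.21.1]{Sze75}, there are polynomials $b_0,b_1$, of degrees at most $q/2$ and $q/2-1$, with
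\[
\eps-b(z)=b_0(z)^2+z(s-z)\,b_1(z)^2 .
\]
Substitute $z=\cut_{G'}$. This is a sum of squares of linear forms, and $s-\cut_{G'}$ is a sum of squares of quadratics. So $\eps-\val_I$ is a sum of squares of polynomials of degree at most $q+1$, and $\SOS_d(I)\le\eps$.

The instance $I$ has only a constant factor more variables than $G$. We finish as in the proof of Theorem~\ref{th:main}, applying Lemma~\ref{lem:transfer} with $c=1-\eps$ and $\gamma=\eps/2$.
\end{proof}

\appendix

\section{From Sherali-Adams to All Linear Programs}\label{app:transfer}

In this appendix we prove Lemma~\ref{lem:transfer}. Arrange $nm$ variables in $n$ rows of length $m$. For $S\in[m]^n$ let $x_S=(x_{j,S_j})_{j\le n}$. For a function $B$ on $\{\pm1\}^{n\times m}$, let
\[
B^S(y)=\E[B(x)\mid x_S=y],
\]
where $x$ is uniform. A \emph{conjunction} $C$ is the indicator of a subcube of $\{\pm1\}^n$, and $|C|$ is the number of coordinates that it fixes.

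\begin{lemma}\label{lem:decomp}
For every $B\ge0$ there are numbers $\lambda_C(S)\ge0$ such that $B^S=\sum_C\lambda_C(S)\,C$ for every $S$, and
\[
\E_S\sum_C\Big(\frac m4\Big)^{|C|}\lambda_C(S)^2\le\E B^2 .
\]
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $b_0=\E[B]$ and $b_i=\E[B\,x_{1,i}]$, where the expectations are over the first row only. These are functions of the remaining rows.

Conditioning on $x_{1,i}=y_1$ and averaging over the rest of the first row turns $B$ into
\[
b_0+y_1b_i=\big(b_0-|b_i|\big)+\mathbf 1[y_1=1]\cdot2\max(b_i,0)+\mathbf 1[y_1=-1]\cdot2\max(-b_i,0).
\]
Call the three functions of the remaining rows that appear here $B_{i,0}$, $B_{i,+}$ and $B_{i,-}$. They are nonnegative, since $B\ge0$. Apply the induction hypothesis to each of them, with $i=S_1$. This gives the required decomposition, and each conjunction comes from exactly one of the three.

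It therefore suffices to bound $\E[B_{i,0}^2+\frac m4(B_{i,+}^2+B_{i,-}^2)]$. At each value of the remaining rows,
\[
\E_i\Big[B_{i,0}^2+\frac m4\big(B_{i,+}^2+B_{i,-}^2\big)\Big]\le b_0^2+\sum_{i=1}^mb_i^2 .
\]
By Bessel's inequality, the right side is at most the average of $B^2$ over the first row.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Let $m=\lceil100n/r\rceil$, and fix any variables beyond the first $nm$ to $1$. Let $I_S$ be the copy of $I$ on the variables $x_S$, and let $f=c-\val_I$. Since $c<\SA_r(I)\le1$, we have $f\le1$.

Suppose that an LP of size $R$ has value at most $c$ on every $I_S$. By \eqref{eq:farkas},
\[
f(x_S)=\sum_{i=0}^R\kappa_i(S)B_i(x).
\]
Discard any $B_i$ that is identically zero, and scale the others to have maximum $1$. Then $0\le\kappa_i(S)\le1$. Conditioning on $x_S=y$ gives $f=\sum_i\kappa_i(S)B_i^S$ for every $S$. Let $\lambda_{i,C}(S)$ be the coefficients that Lemma~\ref{lem:decomp} gives for $B_i$.

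Take a degree-$r$ Sherali-Adams pseudoexpectation with $\pE f\le-\gamma$. Extend it by zero to monomials of degree greater than $r$. Every monomial then has pseudoexpectation in $[-1,1]$. The coefficients of a conjunction have absolute values summing to $1$. So $\pE C\ge-1$ for all $C$, and $\pE C\ge0$ when $|C|\le r$. Hence, for every $S$,
\[
\gamma\le\sum_{i=0}^R\sum_{|C|>r}\lambda_{i,C}(S).
\]

There are $\binom nj2^j$ conjunctions with $|C|=j$. By Cauchy-Schwarz and Lemma~\ref{lem:decomp},
\[
\E_S\sum_{|C|>r}\lambda_{i,C}(S)\le\bigg(\sum_{j>r}\binom nj\Big(\frac8m\Big)^j\bigg)^{1/2}\le\bigg(\sum_{j>r}\Big(\frac{8\ee}{100}\Big)^j\bigg)^{1/2}\le2^{-r}.
\]
Averaging over $S$ gives $\gamma\le(R+1)2^{-r}$, that is, $R\ge\gamma2^r-1$.
\end{proof}

\section{Small Subgraphs Are Sparse}\label{app:sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Fix $\omega$. The nodes of $\mathcal G_\omega$ lie in $t$ layers, one for each edge of $\omega$. Each node has $k$ ports facing each neighboring layer. Between consecutive layers, the $N$ ports on the two sides are matched by the bijection $\phi_{e_{j+1},u_j}\circ\phi_{e_j,u_j}^{-1}$. These matchings are uniform and independent.

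Consider a violating subgraph with $p$ nodes, and let $x=\lceil p/(3L)\rceil\ge1$. It contains a spanning tree and $x+1$ further edges. We describe it by the following data:
\begin{itemize}
\item a root, in at most $tN$ ways;
\item the ports followed by the tree, in at most $(2\ee k)^p$ ways, which is the standard bound on the number of $p$-node subtrees containing the root of a $2k$-ary tree;
\item one port of each further edge, in at most $\binom{2kp}{x+1}\le(6\ee kL)^{x+1}$ ways.
\end{itemize}
Given such a description, expose the tree edges first and then the further edges in turn. Each further edge returns to the $p$ nodes of the tree with probability at most $2kp/(N-2kp)\le4kp/N$.

We have $p\le3Lx$, $p\le N^{1-\delta/2}$, $24\ee k^2L\le\Lambda$, and $(2\ee k)^{3L}\le k^{6L}\le N^{\delta/10}$. So the probability that a violating subgraph with $p$ nodes exists is at most
\[
tN(2\ee k)^p\Big(\frac{24\ee k^2Lp}N\Big)^{x+1}\le t\Lambda p\,\big(N^{\delta/10}\Lambda N^{-\delta/2}\big)^x\le3tL\Lambda\,x\,N^{-\delta x/4}.
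\]
Each $x\ge1$ corresponds to at most $3L$ values of $p$, so the sum over $p$ is at most $\Lambda^2N^{-\delta/4}$. A union bound over the at most $\Lambda$ walks $\omega$ gives failure probability at most $\Lambda^3N^{-\delta/4}=o(1)$.
\end{proof}

\end{document}
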